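\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem*{definition}{Definition}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\db}{\bar\partial}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Regularity of normally hyperbolic circles]{THE REGULARITY OF NORMALLY HYPERBOLIC CIRCLES OF ANALYTIC MAPS BY THE PARAMETERIZATION METHOD:\\ THE SHARP ARITHMETIC CONDITION AND THE PERSISTENCE OF HERMAN RINGS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
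We determine, for each irrational number $\alpha$, the optimal regularity of normally hyperbolic invariant circles of real analytic maps with rotation number $\alpha$. The dimension is arbitrary and there is no smallness assumption.

If $\alpha$ satisfies the condition $\HH$ of Yoccoz, the circle is analytic and its dynamics is analytically conjugate to a rotation. For every other $\alpha$ the circle is of Gevrey class $3$, and there is an example in which no arc of it belongs to a Gevrey class of smaller order.

It follows that attracting Herman rings of real rational maps of the projective plane persist under real perturbations as long as the rotation number lies in $\HH$. Their persistence was conjectured by Bonifant, Dabija and Milnor.

The proof solves an invariance equation over a complex annulus, in low regularity and with the internal dynamics as an unknown. The freedom in the parameterization is then used to make the internal dynamics holomorphic. The exponent $3$ comes from sharp growth estimates for circle diffeomorphisms, which are proved in an appendix.
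\end{abstract}

\maketitle

\section{Introduction}

Normally hyperbolic invariant circles appear after a Neimark--Sacker bifurcation and in periodically forced oscillators. They survive perturbations \cite{Fen71,HPS77}, but they need not be as regular as the map. A phase-locked circle of an analytic map is in general only finitely differentiable. If the rotation number is irrational, the tangential Lyapunov exponent vanishes, and the classical theory shows that the circle is $C^\infty$. It gives no more than this.

In this paper we answer the question that remains: \emph{which irrational rotation numbers force the circle to be analytic, and how regular is it for the others?}

The question arises in complex dynamics. Bonifant, Dabija and Milnor \cite{BDM07} showed that an \emph{analytic} invariant circle with Diophantine rotation number of a real rational map of $\PP^2$ lies in a Herman ring. They also proved that attracting circles persist in $\PP^2(\R)$. They left as a conjecture that the Herman rings in $\PP^2(\C)$ persist too. What is missing is the analyticity of the perturbed circle.

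Let $\HH$ be the set of irrational numbers $\alpha$ such that every analytic circle diffeomorphism with rotation number $\alpha$ is analytically conjugate to a rotation. Following the work of Herman \cite{Her79}, Yoccoz \cite{Yoc02} described $\HH$ arithmetically. It lies strictly between the Diophantine numbers and the Brjuno numbers. His theorem does not apply to a normally hyperbolic circle, since we do not know beforehand that the circle is analytic. We show that $\HH$ is nevertheless the exact condition, and that there is no intermediate behavior: the optimal Gevrey order is $1$ on $\HH$ and $3$ off $\HH$.

\subsection{Description of the Method}

Our formulation resembles that of Yao and de la Llave \cite{YL21}. They compute invariant circles by solving an invariance equation in which the internal dynamics is one of the unknowns. No small divisors appear, and the price is that the equation can be solved only in a finite range of regularities. They also take advantage of identities obtained by differentiating the equation, and of the fact that it is underdetermined.

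We pose the same kind of equation over a thin complex annulus and find a Lipschitz solution. Differentiating with respect to $\bar z$ gives a linear hyperbolic equation for the failure of the solution to be holomorphic. This failure is therefore summable along orbits. We can then use the underdetermination to replace the internal dynamics by a holomorphic map, to which the theorem of Yoccoz applies. The result is an invariant annulus, on which the linear equation forces the original solution to be holomorphic.

For general $\alpha$, the same linear equation bounds the $\db$-derivative in terms of the time that orbits need to leave the annulus. This leads to the Gevrey estimates.

\subsection{Some Remarks on Comparison with Other Results}

\begin{itemize}
\item KAM theory gives analytic normally hyperbolic tori with Diophantine frequency near approximate ones; see for example \cite{CCL13,CH17}. For Diophantine $\alpha$, analyticity can also be approached by combining such results with the smooth linearization theorem \cite{Her79,Yoc84}; a bootstrap of regularity of this kind is in \cite{CCL13}. For the Liouville numbers in $\HH$ that argument cannot begin, because $C^\infty$ dynamics need not be even $C^1$ conjugate to a rotation.

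\item Yampolsky \cite{Yam21} proved that Herman rings with rotation number of bounded type survive, in codimension one, small two-dimensional perturbations of one-dimensional maps; see also \cite{GY26}. Krikorian \cite{Kri25} constructed Herman rings for H\'enon maps. These works allow complex parameters, which we do not. On the other hand, we reach the optimal set of rotation numbers, and our maps need not be close to any model.

\item The closest precedent for our use of quasiconformal maps is due to Lyubich, Radu and Tanase \cite{LRT20}. They showed that, on a center manifold of a fixed point with one neutral eigenvalue, a holomorphic germ is quasiconformally conjugate to a holomorphic map. Lemmas~\ref{lem:dbar} and~\ref{lem:straight} adapt their idea to invariant circles. The invariant conformal structure is built as in \cite{Sul81,Tuk80}. Reading regularity from the decay of a $\db$-derivative is the method of Dyn'kin \cite{Dyn93}.

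\item Watanabe \cite{Wat07} proved that the derivatives of the iterates of a $C^2$ circle diffeomorphism without periodic points grow subquadratically. He also gave analytic examples of almost quadratic growth. We need a quadratic bound for the \emph{sum} of the derivatives, and examples for \emph{every} rotation number outside $\HH$. Our examples come from a quantitative form of the inverse renormalization of Yoccoz \cite{Yoc02}.
\end{itemize}

\subsection{Organization of the Paper}

Section~\ref{sec:setup} introduces the invariance equation and the identity behind the proof. Section~\ref{sec:classes} recalls the Gevrey classes and the condition $\HH$. The results are stated in Section~\ref{sec:results} and proved in Section~\ref{sec:proof}. Appendix~\ref{app} contains the growth estimates and concerns only circle maps. For standard facts on quasiconformal maps we refer to \cite{AIM09}.

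\section{Setup of the Problem}\label{sec:setup}

We write $\T=\R/\Z$, $z=x+iy$ and $\A_\delta=\{z\in\C/\Z:|y|<\delta\}$. The supremum norm is $\|\cdot\|$. The letters $C,c$ denote positive constants that may change from line to line.

\subsection{Normally Hyperbolic Circles}

Let $M$ be a real analytic manifold of dimension $d\ge2$, let $\Gamma\subset M$ be a $C^1$ embedded circle, and let $f$ be a real analytic map from a neighborhood of $\Gamma$ to $M$. We do not assume that $f$ is invertible.

\begin{definition}
We call $\Gamma$ a \emph{normally hyperbolic circle with irrational rotation number} $\alpha$ if:
\begin{enumerate}
\item $g=f|_\Gamma$ is an orientation preserving $C^1$ diffeomorphism of $\Gamma$ with rotation number $\alpha\notin\mathbb Q$;
\item the normal bundle $T_\Gamma M/T\Gamma$ has a continuous splitting $N^s\oplus N^u$ such that $Df$ maps $N^s$ into $N^s$ and $N^u$ isomorphically onto $N^u$, and
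\[
\|Df^n|_{N^s}\|+\|(Df^n|_{N^u})^{-1}\|\le Ce^{-cn},\qquad n\ge0 .
\]
\end{enumerate}
Either bundle may be zero. If $N^u=0$, the circle is \emph{attracting}.
\end{definition}

The usual domination conditions are automatic. Indeed, $\frac1n\log Dg^n$ converges uniformly to a constant by unique ergodicity. Since $Dg^n$ has average one, we get
\begin{equation}\label{eq:zero}
\tfrac1n\log Dg^n\longrightarrow0\quad\text{uniformly.}
\end{equation}

\begin{lemma}[Adapted coordinates]\label{lem:coord}
After passing to a double cover of a neighborhood of $\Gamma$ and replacing $f$ by an iterate, we may assume the following. There are analytic coordinates $(x,w)\in\T\times\R^{d-1}$ in which $f=(f_1,f_2)$ and $\Gamma$ is the graph of a $C^1$ function $\gamma$. Put
\[
g(x)=f_1(x,\gamma(x)),\qquad m=\max(\|Dg\|,\|Dg^{-1}\|),\qquad \nu=\tfrac12(2m)^{-6},
\]
\[
N(x)=\partial_wf_2(x,\gamma(x))-\gamma'(g(x))\,\partial_wf_1(x,\gamma(x)).
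\]
There is a continuous $P_0:\T\to GL(d-1,\R)$ such that
\begin{equation}\label{eq:blocks}
(P_0\circ g)^{-1}NP_0=L_0=\diag(L_0^s,L_0^u),\qquad \|L_0^s\|<\nu,\quad\|(L_0^u)^{-1}\|<\nu .
\end{equation}
\end{lemma}

\begin{proof}
The map $f$ lifts to the connected double cover of a tubular neighborhood, where $N^s$ and $N^u$ are trivial. Take a $C^1$ chart sending $\Gamma$ to $\T\times\{0\}$, and approximate it in $C^1$ by an analytic chart \cite{Gra58}. Then $\Gamma$ becomes a graph. We identify its normal bundle with $\T\times\R^{d-1}$ by $(\dot x,\dot w)\mapsto\dot w-\gamma'\dot x$. The map induced by $Df$ is then $N$. Let $P_0$ be a frame adapted to the splitting. By \eqref{eq:zero}, the inequalities in \eqref{eq:blocks} hold for a high iterate.
\end{proof}

For $v=(v^s,v^u)\in\C^{d-1}$ we use the norm $\max(|v^s|,|v^u|)$.

\subsection{The Invariance Equation over a Complex Annulus}

The map $f$ extends holomorphically to a complex neighborhood of $\Gamma$. We look for an extension $\varphi:\A_\delta\to\C^{d-1}$ of $\gamma$ and an extension $a$ of $g$ such that
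\begin{equation}\label{eq:inv}
\begin{aligned}
a(z)&=f_1(z,\varphi(z)) &&\text{for }z\in\A_\delta,\\
\varphi(a(z))&=f_2(z,\varphi(z)) &&\text{for }z\in\A_\delta\cap a^{-1}(\A_\delta).
\end{aligned}
\end{equation}
With $W(z)=(z,\varphi(z))$, this is the equation $f\circ W=W\circ a$. Neither unknown is required to be holomorphic.

Suppose that $\varphi$ is Lipschitz and $a$ is bi-Lipschitz, so that the chain rule holds almost everywhere. We apply $\db$ to \eqref{eq:inv} and use $\db(\varphi\circ a)=(\partial\varphi\circ a)\,\db a+(\db\varphi\circ a)\,\overline{\partial a}$. This gives
\begin{equation}\label{eq:identity}
\db a=\partial_wf_1\,\db\varphi,\qquad
\overline{\partial a}\;\,\db\varphi\circ a=\big[\partial_wf_2-(\partial\varphi\circ a)\,\partial_wf_1\big]\,\db\varphi ,
\end{equation}
where the derivatives of $f$ are evaluated at $W(z)$. The matrix in brackets will be close to $N(x)$. Thus $\db\varphi$ is transported by a hyperbolic cocycle, with no forcing term.

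\subsection{Underdetermination of the Invariance Equation}

If $f\circ W=W\circ a$ and $h$ is a homeomorphism, then $(W\circ h^{-1},h\circ a\circ h^{-1})$ solves the same equation. We will choose $h$ quasiconformal, in such a way that $h\circ a\circ h^{-1}$ is holomorphic. We will not need any smoothness of $h$, because the only property that we bring back through it is the existence of an invariant neighborhood of $\T$.

\section{Classes of Functions and of Rotation Numbers}\label{sec:classes}

\subsection{Gevrey Classes}

Let $s\ge1$. A function $u$ is of \emph{Gevrey class} $s$ if locally $|D^ku|\le C^{k+1}(k!)^s$ for all $k\ge0$. Class $1$ consists of the analytic functions. A function of class $s$ on $\T$ has Fourier coefficients $|\hat u_l|\le C\exp(-c|l|^{1/s})$. A curve is of class $s$ if it is locally the graph of a function of class $s$ in analytic coordinates. This does not depend on the coordinates.

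\subsection{The Condition $\HH$}

For irrational $\alpha$, let $\alpha_0=\{\alpha\}$ and $\alpha_{n+1}=\{1/\alpha_n\}$, where the braces denote the fractional part. Put
\[
\ell_n=\log\frac1{\alpha_n},\qquad V_n=\sum_{j<n}\ell_j,\qquad B(\alpha)=\sum_{n\ge0}e^{-V_n}\ell_n .
\]
Recall that $\alpha_n\alpha_{n+1}<1/2$, and that $\alpha$ is a \emph{Brjuno number} if $B(\alpha)<\infty$. For $\omega\in(0,1)$ and $t\ge0$ define
\[
r_\omega(t)=\begin{cases}e^t,&t\le\log(1/\omega),\\ \omega^{-1}\big(t-\log(1/\omega)+1\big),&t\ge\log(1/\omega).\end{cases}
\]

\begin{theorem}[Yoccoz \cite{Yoc02}; see also \cite{EFK18}]\label{thm:yoccoz}
An irrational number $\alpha$ belongs to $\HH$ if and only if it is a Brjuno number and, for every $j\ge0$, there is $n\ge j$ with
\[
r_{\alpha_{n-1}}\circ\dots\circ r_{\alpha_j}(0)\ge B(\alpha_n).
\]
Every Diophantine number belongs to $\HH$.
\end{theorem}

\begin{remark}\label{rem:mult}
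If $\alpha\in\HH$ and $k\ge1$, then $k\alpha/2\in\HH$. Indeed, let $g$ be an analytic lift with rotation number $k\alpha/2$, and let $h$ be its Denjoy conjugacy. The map $x\mapsto g^2(kx)/k$ has rotation number $\alpha$ and is linearized by $x\mapsto h(kx)/k$. The linearization is unique up to a constant, so $h$ is an analytic diffeomorphism. Hence the reductions in Lemma~\ref{lem:coord} preserve the condition $\HH$.
\end{remark}

\section{Statement of the Results}\label{sec:results}

\begin{theorem}\label{thm:main}
Let $\alpha$ be irrational.
\begin{enumerate}
\item[(a)] If $\alpha\in\HH$, every normally hyperbolic circle of a real analytic map with rotation number $\alpha$ is analytic, and its dynamics is analytically conjugate to the rotation by $\alpha$.
\item[(b)] For any $\alpha$, every such circle is of Gevrey class $3$.
\item[(c)] If $\alpha\notin\HH$, there is a real analytic diffeomorphism of $\T\times\R$ with an attracting normally hyperbolic circle of rotation number $\alpha$, no arc of which is of Gevrey class $s$ for any $s<3$.
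\end{enumerate}
\end{theorem}

In dimension two, the foliation by stable manifolds is then analytic as well.

\begin{corollary}\label{cor:iso}
Let $\Gamma$ be a two-sided attracting normally hyperbolic circle of an analytic local diffeomorphism $f$ of a surface, with rotation number $\alpha\in\HH$. There are a constant $\lambda$ with $0<|\lambda|<1$ and an analytic diffeomorphism $W$, from a neighborhood of $\T\times\{0\}$ onto a neighborhood of $\Gamma$, such that
\[
f\circ W(\theta,s)=W(\theta+\alpha,\lambda s).
\]
\end{corollary}

By a \emph{Herman ring} we mean a holomorphically embedded invariant annulus on which the map is conformally conjugate to an irrational rotation. The \emph{transverse exponent} of a circle in a surface is the integral of the logarithm of the norm of the normal derivative, with respect to the invariant measure of the circle.

\begin{corollary}\label{cor:rings}
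Let $f_0$ be a rational map of $\PP^2$ with real coefficients. Let $\Gamma_0\subset\PP^2(\R)$ be a $C^1$ circle free of indeterminacy points, on which $f_0$ acts as a diffeomorphism with irrational rotation number and negative transverse exponent. For real rational maps $f$ of the same degree close to $f_0$, let $\Gamma_f$ be the invariant circle that continues $\Gamma_0$.

Whenever the rotation number of $\Gamma_f$ belongs to $\HH$, the circle $\Gamma_f$ lies in a Herman ring of $f$. This ring attracts a neighborhood of $\Gamma_f$ in $\PP^2(\C)$.
\end{corollary}

\begin{remark}
The rotation number of $\Gamma_f$ is continuous in $f$. Along any path of maps on which it is not constant, Corollary~\ref{cor:rings} gives attracting Herman rings for uncountably many parameters.
\end{remark}

\begin{remark}
Part (c) shows that $\HH$ is optimal among analytic maps. We do not claim that the examples can be chosen rational.
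\end{remark}

\section{Proof of the Results}\label{sec:proof}

In Sections~\ref{ss:solve}--\ref{ss:gevrey} we work in the coordinates of Lemma~\ref{lem:coord}.

\subsection{Solving the Invariance Equation}\label{ss:solve}

\begin{lemma}\label{lem:solve}
Given $\varepsilon_1>0$, there are $\delta\in(0,\varepsilon_1)$, a Lipschitz map $\varphi$ on $\overline{\A}_\delta$ extending $\gamma$, and an orientation preserving homeomorphism $a$ of $\C/\Z$ extending $g$, which satisfy \eqref{eq:inv} and commute with complex conjugation. Moreover, $a$ and $a^{-1}$ are $2m$-Lipschitz, and almost everywhere
\[
|\partial\varphi(z)-\gamma'(x)|+|\db\varphi(z)|\le\varepsilon_1 .
\]
\end{lemma}

\begin{proof}
Let $\varepsilon>0$ be small. The constants $C$ below do not depend on $\varepsilon$. The function
\[
\tilde\gamma(z)=\gamma(x)+\tfrac i2\big(\gamma(x+y)-\gamma(x-y)\big)
\]
is $C^1$, and its differential at $x\in\T$ is multiplication by $\gamma'(x)$. Choose real smooth approximations $P$ of $P_0$ and $L=\diag(L^s,L^u)$ of $L_0$. We require that $L$ satisfy the inequalities in \eqref{eq:blocks}, and that $\|(P\circ g)^{-1}NP-L\|<\varepsilon^2$.

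In the $C^1$ coordinates $(z,v)$ given by $w=\tilde\gamma(z)+P(x)v$, write the map as
\[
(z,v)\longmapsto\big(G(z,v),\,L(x)v+R(z,v)\big).
\]
On $\T\times\{0\}$ we have $G=g$, $D_zG=g'\,\mathrm{Id}$, $R=0$, $D_zR=0$ and $D_vR=(P\circ g)^{-1}NP-L$. So for small $\delta$, on the set $|y|,|v|\le\delta$,
\[
\|D_zG-g'(x)\,\mathrm{Id}\|\le\varepsilon,\qquad\|D_vG\|\le C,\qquad\|D_zR\|+\|D_vR\|\le\varepsilon^2 .
\]
We also take $\delta$ so small that the derivatives of $P$, $L$ and $(L^u)^{-1}$ are at most $\varepsilon/\delta$.

Let $\mathcal X$ be the set of $\varepsilon$-Lipschitz maps $\Phi:\overline\A_\delta\to\C^{d-1}$ that vanish on $\T$ and commute with conjugation. It is complete in the supremum norm, and $\|\Phi\|\le\varepsilon\delta$ on $\mathcal X$. Let $\pi:\C/\Z\to\overline\A_\delta$ be the nearest point projection, and put
\[
a_\Phi(z)=G\big(\pi z,\Phi(\pi z)\big)+z-\pi z .
\]
Almost everywhere, the real matrix $Da_\Phi$ is within $C\varepsilon$ of $\diag(g',g')$ in $\A_\delta$, and within $C\varepsilon$ of $\diag(g',1)$ outside. Hence $\|Da_\Phi\|\le2m$ and $\langle Da_\Phi\zeta,\zeta\rangle\ge|\zeta|^2/(2m)$. The lift of $a_\Phi$ is thus Lipschitz and strongly monotone. It follows that $a_\Phi$ is an orientation preserving homeomorphism, and that $a_\Phi^{\pm1}$ are $2m$-Lipschitz. Furthermore, $a_\Phi=g$ on $\T$, and
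\begin{equation}\label{eq:adiff}
\|a_\Phi^{\pm1}-a_\Psi^{\pm1}\|\le C\|\Phi-\Psi\| .
\end{equation}

Define an operator $\mathcal T$ by
\begin{align*}
(\mathcal T\Phi)^s&=\big[L^s\Phi^s+R^s(\cdot,\Phi)\big]\circ\pi\circ a_\Phi^{-1},\\
(\mathcal T\Phi)^u&=(L^u)^{-1}\big[\Phi^u\circ\pi\circ a_\Phi-R^u(\cdot,\Phi)\big].
\end{align*}
The map $\mathcal T\Phi$ vanishes on $\T$ and commutes with conjugation. Its Lipschitz constant is at most $2m\nu\varepsilon+C\varepsilon^2\le\varepsilon$. By \eqref{eq:adiff},
\[
\|\mathcal T\Phi-\mathcal T\Psi\|\le(\nu+C\varepsilon)\|\Phi-\Psi\| .
\]
So $\mathcal T$ has a fixed point $\Phi\in\mathcal X$. Put $a=a_\Phi$ and $\varphi=\tilde\gamma+P\Phi$. If $z$ and $a(z)$ lie in $\A_\delta$, the fixed point equation reads
\[
\Phi(a(z))=L(x)\Phi(z)+R(z,\Phi(z)),
\]
which gives \eqref{eq:inv}. Finally, $P\Phi$ is $C\varepsilon$-Lipschitz, so the last assertion holds when $\varepsilon$ and $\delta$ are small.
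\end{proof}

\subsection{Estimates on the $\db$-Derivative}

For $z\in\A_\delta$ define the \emph{exit time}
\[
n(z)=\sup\{n\ge0:\ a^j(z)\in\A_\delta\text{ for all }|j|\le n\}\in[0,\infty].
\]

\begin{lemma}\label{lem:dbar}
If $\varepsilon_1$ is small enough, then for almost every $z\in\A_\delta$,
\begin{equation}\label{eq:decay}
|\db\varphi(z)|+|\db a(z)|\le C\,(2m)^{-5n(z)} .
\end{equation}
\end{lemma}

\begin{proof}
The maps $a^{\pm1}$ preserve null sets. We may therefore restrict ourselves to an invariant set of full measure on which \eqref{eq:identity} holds wherever it makes sense. Put $\xi(z)=P_0(x)^{-1}\db\varphi(z)$, a bounded function. By \eqref{eq:identity}, \eqref{eq:blocks} and Lemma~\ref{lem:solve},
\[
\overline{\partial a(z)}\,\xi(a(z))=\big(L_0(x)+E(z)\big)\xi(z),\qquad z\in\A_\delta\cap a^{-1}(\A_\delta),
\]
where $\|E\|\le\nu$ if $\varepsilon_1$ is small. We also have $(2m)^{-1}\le|\partial a|\le2m$. If $n(z)\ge1$, we read the stable component at $a^{-1}(z)$ and the unstable component at $z$. This gives
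\[
|\xi^s(z)|\le4m\nu\,|\xi(a^{-1}(z))|,\qquad|\xi^u(z)|\le2m\nu\,|\xi(a(z))|+\nu^2|\xi(z)| .
\]
Hence $|\xi(z)|\le4m\nu\max_\pm|\xi(a^{\pm1}(z))|$. Now $4m\nu=(2m)^{-5}$ and $n(a^{\pm1}(z))\ge n(z)-1$, so the bound for $\db\varphi$ follows by induction. The bound for $\db a$ follows from \eqref{eq:identity}.
\end{proof}

From now on $\delta$, $\varphi$ and $a$ are fixed.

\subsection{Straightening the Internal Dynamics: Proof of Theorem~\ref{thm:main}(a)}

\begin{lemma}\label{lem:straight}
There is a quasiconformal homeomorphism $h$ of $\C/\Z$, preserving $\T$ and its orientation, such that $h\circ a\circ h^{-1}$ is holomorphic near $\T$.
\end{lemma}

\begin{proof}
The conformal structures on an oriented real plane form a hyperbolic plane, on which orientation preserving linear maps act by isometries. Let $\sigma_0$ be the standard structure. Since $a$ is bi-Lipschitz, the distance from $\sigma_0$ to $Da(z)^*\sigma_0$ is at most $C|\db a(z)|$.

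If $z,a(z),\dots,a^j(z)$ lie in $\A_\delta$, then $n(a^k(z))\ge\min(k,j-k)$ for $0\le k\le j$. By \eqref{eq:decay}, for almost every such $z$,
\begin{equation}\label{eq:uqc}
\operatorname{dist}\big(\sigma_0,Da^j(z)^*\sigma_0\big)\le C\sum_{k=0}^{j}(2m)^{-5\min(k,j-k)}\le C .
\end{equation}
The same bound follows for negative $j$.

For $z\in\A_\delta$, let $J(z)$ be the largest interval of integers containing $0$ such that $a^j(z)\in\A_\delta$ for all $j\in J(z)$. Put
\[
\Sigma(z)=\{Da^j(z)^*\sigma_0:\ j\in J(z)\}.
\]
By \eqref{eq:uqc}, these sets are uniformly bounded. Let $\sigma(z)$ be the center of the smallest closed disk containing $\Sigma(z)$. It is measurable in $z$, being the limit of the centers obtained from $|j|\le k$ as $k\to\infty$. If $z$ and $a(z)$ lie in $\A_\delta$, then $\Sigma(z)=Da(z)^*\Sigma(a(z))$, and therefore $\sigma(z)=Da(z)^*\sigma(a(z))$.

Put $\sigma=\sigma_0$ outside $\A_\delta$. Then $\sigma$ is bounded and symmetric under conjugation. By the measurable Riemann mapping theorem, there is a unique quasiconformal $h$ that fixes $0$ and both ends of the cylinder and satisfies $h^*\sigma_0=\sigma$. By uniqueness, $h$ commutes with conjugation, so it preserves $\T$ and its orientation. The map $h\circ a\circ h^{-1}$ is $1$-quasiconformal on $h(\A_\delta\cap a^{-1}(\A_\delta))$, hence holomorphic there.
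\end{proof}

Suppose that $\alpha\in\HH$. By Remark~\ref{rem:mult}, the restriction of $h\circ a\circ h^{-1}$ to $\T$ is an analytic diffeomorphism with rotation number in $\HH$. It is analytically conjugate to a rotation, so $\T$ has arbitrarily small invariant complex neighborhoods. Pulling one back by $h$, we find an open set $U$ with $\T\subset U\subset\A_\delta$ and $a(U)=U$.

On $U$ we have $n(z)=\infty$, so $\db\varphi=0$ almost everywhere by \eqref{eq:decay}. Since $\varphi$ is Lipschitz, it is holomorphic on $U$. Thus $\Gamma$ is analytic. The original map then restricts to an analytic diffeomorphism of $\Gamma$ with rotation number $\alpha\in\HH$, and (a) follows. \qed

\subsection{Estimates on the Exit Time: Proof of Theorem~\ref{thm:main}(b)}\label{ss:gevrey}

On a disk $\Delta$ of radius $\delta/2$ with real center, the Cauchy--Pompeiu formula gives
\begin{equation}\label{eq:CP}
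\varphi(z)=\varphi_0(z)+\frac1\pi\int_\Delta\frac{\db\varphi(\zeta)}{z-\zeta}\,dA(\zeta),
\end{equation}
where $\varphi_0$ is holomorphic and bounded independently of $\Delta$.

We first use a crude bound. Since $a^{\pm1}$ are $2m$-Lipschitz and preserve $\T$, we have $(2m)^{n(z)+1}|y|\ge\delta$. Hence $|\db\varphi(z)|\le C|y|^5$ by \eqref{eq:decay}. We can therefore differentiate \eqref{eq:CP} four times along the real axis, and $\gamma$ and $g$ are $C^4$.

For real $\theta$, expand $1/(z-\zeta)$ to first order at $z=\theta$. The remainder has modulus $|z-\theta|^2|\zeta-\theta|^{-2}|\zeta-z|^{-1}$. So \eqref{eq:CP} gives $\varphi(z)=\gamma(\theta)+\gamma'(\theta)(z-\theta)+O(|z-\theta|^2)$, uniformly in $\theta$. Using \eqref{eq:inv} and the fact that $a$ is bi-Lipschitz, we obtain, for $z$ near $\theta$,
\begin{equation}\label{eq:taylor}
a^{\pm1}(z)=g^{\pm1}(\theta)+Dg^{\pm1}(\theta)(z-\theta)+O(|z-\theta|^2).
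\end{equation}

Now let $z=x+iy$ and $d_k=|a^k(z)-g^k(x)|$. As long as $d_k$ is small, \eqref{eq:taylor} gives
\[
d_{k+1}\le Dg(g^k(x))\,d_k\,e^{Cd_k}.
\]
Suppose that $|y|\sum_{k\le n}Dg^k(x)\le c$, with $c$ small. By induction, $d_k\le2|y|Dg^k(x)\le2c<\delta$ for all $k\le n$. The same argument applies to backward iterates. By Theorem~\ref{thm:growth}(i) in Appendix~\ref{app}, the sums are $O(n^2)$. Hence $n(z)\ge c|y|^{-1/2}-C$, and
\[
|\db\varphi(z)|\le C\exp\big(-c|y|^{-1/2}\big).
\]
We can now differentiate \eqref{eq:CP} any number of times at the center of $\Delta$. This gives
\[
\|D^k\gamma\|\le C^{k+1}k!\Big(1+\sup_{y>0}y^{-k-1}e^{-c/\sqrt y}\Big)\le C^{k+1}k!\,(2k+2)!\le C^{k+1}(k!)^3 .
\]
This proves (b). \qed

\subsection{The Examples: Proof of Theorem~\ref{thm:main}(c)}

Let $\alpha\notin\HH$, and let $g$ be given by Theorem~\ref{thm:growth}(ii). Let $\mathcal E$ be the Banach space of bounded holomorphic functions on $\A_1$ that are real on $\T$. For $\lambda\in[\frac14,\frac12]$ and $\eta\in\mathcal E$ consider
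\[
f(x,w)=\big(g(x),\,\lambda(w+\eta(x))\big),\qquad\gamma_{\lambda,\eta}=\sum_{n\ge1}\lambda^n\,\eta\circ g^{-n}.
\]
By \eqref{eq:zero}, the series converges in $C^1$. Its graph is an attracting normally hyperbolic circle of $f$ with rotation number $\alpha$.

For rational $s\in[1,3)$ and an integer $j\ge1$, let $Z_{s,j}$ be the closed set of pairs $(\lambda,\eta)$ for which the Fourier coefficients of $\gamma_{\lambda,\eta}$ satisfy
\[
|\hat\gamma_l(\lambda,\eta)|\le j\exp(-|l|^{1/s}/j)\quad\text{for all }l\in\Z .
\]
We claim that $Z_{s,j}$ has empty interior. To isolate a single term of the series we use its holomorphic dependence on $\lambda$, in the spirit of \cite{Ily79}.

Suppose that $Z_{s,j}$ contains the product of a closed interval $I$ and a ball. By linearity in $\eta$,
\begin{equation}\label{eq:fourier}
|\hat\gamma_l(\lambda,\eta)|\le C\|\eta\|_{\mathcal E}\exp(-c|l|^{1/s})
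\end{equation}
for all $\lambda\in I$ and all $\eta$ in the complexification of $\mathcal E$. Each $\hat\gamma_l$ is holomorphic in $\lambda$ and bounded by $3\|\eta\|_{\mathcal E}$ for $|\lambda|\le\frac34$. Apply the two constants theorem in this disk slit along $I$. It shows that \eqref{eq:fourier} holds for $|\lambda|\le\frac18$, with other constants. By Cauchy's estimates,
\[
\big|\widehat{(\eta\circ g^{-n})}_l\big|\le C\,8^n\|\eta\|_{\mathcal E}\exp(-c|l|^{1/s}).
\]

Take $\eta(x)=e^{2\pi inx}$. The function $u=\exp(2\pi in\,g^{-n})$ has modulus one, and $|\hat u_l|\le C\exp(9n-c|l|^{1/s})$. So $u$ is the sum of a trigonometric polynomial of degree at most $Cn^s$ and a function of $C^1$ norm at most $C$. The polynomial is bounded by $1+C$, and Bernstein's inequality gives
\[
2\pi n\,\|Dg^{-n}\|=\|u'\|\le Cn^s .
\]
Since $s-1<2$, this contradicts the choice of $g$ and proves the claim.

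By Baire's theorem, some pair $(\lambda,\eta)$ lies in none of the sets $Z_{s,j}$. The corresponding function $\gamma$ is not of Gevrey class $s$ on $\T$ for any $s<3$. The set of points near which $\gamma$ is of class $s$ is open. It is invariant under $g$, because $\gamma\circ g=\lambda(\gamma+\eta)$. Since $g$ is minimal, this set is empty. \qed

\subsection{Proof of the Corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:iso}]
By Theorem~\ref{thm:main}(a), there are analytic coordinates in which, on a complex neighborhood of $\T\times\{0\}$,
\begin{equation}\label{eq:normal}
f(z,w)=\big(z+\alpha+O(w),\ N(z)w+O(w^2)\big).
\end{equation}
Here $N$ does not vanish on $\T$. Since $\alpha$ is a Brjuno number, $|e^{2\pi il\alpha}-1|^{-1}$ grows subexponentially in $l$. Hence $\log|N|$ is analytically cohomologous to its average. Rescaling $w$, we may assume that $N$ is a constant $\lambda$, with $0<|\lambda|<1$.

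An orbit $(z_n,w_n)$ that starts close to $\T\times\{0\}$ stays in the domain of \eqref{eq:normal} and satisfies $|w_n|\le C|\lambda|^n|w_0|$. Therefore $(z_n-n\alpha,\lambda^{-n}w_n)$ converges uniformly to a holomorphic function of $(z_0,w_0)$. This function conjugates $f$ to $(\theta+\alpha,\lambda s)$. It is the identity on $\T\times\{0\}$ and has Jacobian one there. Its inverse is $W$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rings}]
The logarithm of the norm of the normal derivative is bounded above by a continuous function with negative integral. By unique ergodicity, $\Gamma_0$ is an attracting normally hyperbolic circle. By \eqref{eq:zero} and the persistence theorem (\cite{Fen71,HPS77}, and \cite{BLZ08} for noninvertible maps), $\Gamma_f$ is a $C^1$ circle on which $f$ is a diffeomorphism, and its normal bundle is uniformly contracted.

If the rotation number $\alpha$ of $\Gamma_f$ is in $\HH$, Theorem~\ref{thm:main}(a) gives an analytic embedding $W:\T\to\PP^2(\R)$ with $f\circ W(\theta)=W(\theta+\alpha)$. As in \cite{BDM07}, the extension of $W$ to a thin complex annulus parameterizes a Herman ring. Near $\Gamma_f$, on a double cover if necessary, $f$ has the form \eqref{eq:normal}, and some iterate contracts $|w|$ by a factor $\frac12$. The total drift of $\operatorname{Im}z$ along an orbit is then $O(|w_0|)$. So all orbits that start near $\Gamma_f$ converge to the ring.
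\end{proof}

\appendix

\section{The Growth of Derivatives of Circle Diffeomorphisms}\label{app}

We identify circle maps with their lifts to $\R$, so that rotation numbers are real numbers.

\begin{theorem}\label{thm:growth}
\begin{enumerate}
\item[(i)] If $g$ is a $C^3$ circle diffeomorphism with irrational rotation number, then
\[
S_n:=\Big\|\sum_{0\le k<n}Dg^k\Big\|=O(n^2).
\]
\item[(ii)] For every irrational $\alpha\notin\HH$, there is an analytic circle diffeomorphism $g$ with rotation number $\alpha$ such that
\[
\limsup_{n\to\infty}\frac{\log\|Dg^{-n}\|}{\log n}=2 .
\]
\end{enumerate}
\end{theorem}

\subsection{Proof of the Upper Bound}

Let $p_j/q_j$ be the convergents of the rotation number. Let $I_j(x)$ be the interval between $x$ and $g^{q_j}(x)-p_j$, and put $M_j=\max_x|I_j(x)|$. We use the following classical facts (\cite{Yoc84}; see also \cite[Section 2.3]{EFK18}).
\begin{itemize}
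\item The map $g$ is topologically conjugate to a rotation, and $M_j\to0$. The intervals $g^k(I_j(x))$, $0\le k<2q_{j+1}$, cover the circle.
\item We have $\|\log Dg^{q_j}\|\le C$. For $0\le k\le q_{j+1}$, the distortion of $g^k$ on $I_j(x)$ is at most $C$.
\item (Yoccoz) For $0\le k\le q_{j+1}$, we have $|D\log Dg^k(x)|\le CM_j^{1/2}/|I_j(x)|$.
\end{itemize}

Given a large $n$, choose $j$ with $q_{j+1}\le n/16<q_{j+2}$. Put
\[
q=q_{j+1},\qquad b=\lceil n/q\rceil\le2n/q,\qquad G=g^q-p_{j+1},\qquad U=\sum_{0\le k<q}g^k .
\]
The first two facts give $U'(x)\,|I_j(x)|\ge c$. The third then gives $|D\log Dg^k|\le CM_j^{1/2}U'$ for $0\le k\le q$. Summing over $k$, we get $|D\log U'|\le CM_j^{1/2}U'$.

Let $\hat G=U\circ G\circ U^{-1}$. Then
\[
D\hat G\circ U=\frac{(U'\circ G)\,DG}{U'}=\frac1{U'}\sum_{0\le k<q}(DG\circ g^k)\,Dg^k\le C .
\]
Differentiating the logarithm of the first quotient, we obtain
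\[
|D\log D\hat G|\le\eta,\qquad|D^2\hat G|\le\eta,\qquad\text{where }\eta=CM_j^{1/2}.
\]
Note that $\eta\to0$ as $n\to\infty$.

Fix $x$. Put $u_i=\hat G^i(U(x))$, $v=|\hat G-\id|>0$ and $v_i=v(u_i)$. The chain rule gives
\begin{equation}\label{eq:factor}
\sum_{0\le k<bq}Dg^k(x)=U'(x)\sum_{0\le i<b}D\hat G^i(u_0).
\end{equation}
The sum $\sum_{i<b}v_i$ is the total length of the images under $g^k$, $0\le k<q$, of the interval between $x$ and $G^b(x)$. In the coordinate of the rotation, these intervals have length at most $b/q_{j+2}$, and their initial points are $1/(2q)$-separated. So they cover each point of the circle at most $2qb/q_{j+2}+1\le65$ times. Hence $\sum_{i<b}v_i\le65$. For large $n$, the bound on $D\log D\hat G$ then gives
\[
D\hat G^i(u_0)\le e^{65\eta}\,v_i/v_0\le2v_i/v_0,\qquad 0\le i<b .
\]

Since $v>0$ and $|v''|\le\eta$ on $\R$, we have $|v'|\le\sqrt{2\eta v}$. By Taylor's formula,
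\[
v_{i+1}\le v_i\big(1+\sqrt{\eta v_i/2}\big)^2 .
\]
If $\eta v_0b^2\le1/16$, induction gives $v_i\le e^{i/(2b)}v_0\le2v_0$ for $i\le b$. The last sum in \eqref{eq:factor} is then at most $4b$. Otherwise, that sum is at most $130/v_0\le C\eta b^2$. Since $n/q\ge16$, we conclude that, for all large $n$,
\[
\frac{S_n}{n^2}\le\frac{S_q}{q^2}\max\Big(\frac{8q}n,\,C\eta\Big)\le\frac12\,\frac{S_q}{q^2}.
\]
As $q<n$, part (i) follows by induction. \qed

\subsection{One Step of Inverse Renormalization}

For a circle diffeomorphism $F$ and $N\ge1$, put $\Lambda(F,N)=\max_{|k|\le N}\|DF^k\|$.

Let $F$ be analytic with rotation number $1/\omega>1$. The quotient $\R/F$ is an analytic circle. So there is an increasing analytic diffeomorphism $K$ of $\R$ with $K\circ F=K+1$. For any such $K$, the formula
\begin{equation}\label{eq:unrenorm}
F_-(K(t))=K(t+1)
\end{equation}
defines an analytic circle diffeomorphism $F_-$ with rotation number $\omega$.

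Let $t\in[0,1]$ and $|k|\le N$. Then $F^k(t)-j\in[0,1]$ for some integer $j$ with $|j|\le3N/\omega$. Differentiating the identity $K(F^k(t)-j)=F_-^{-j}(K(t)+k)$, we get
\begin{equation}\label{eq:transfer}
\Lambda(F_-,3N/\omega)\ge\frac{\min_{[0,1]}K'}{\max_{[0,1]}K'}\,\Lambda(F,N).
\end{equation}

Let $\mathcal S(\beta,X)$ be the set of analytic lifts with rotation number $\beta$ that extend univalently to the strip $2\pi|y|<X$. For $F\in\mathcal S(\beta,X)$ we have, with an absolute constant,
\begin{equation}\label{eq:koebe}
|F(z)-z-\beta|+|F'(z)-1|\le Ce^{2\pi|y|-X}\quad\text{if }2\pi|y|\le X-8 .
\end{equation}
Indeed, $F''/F'$ is periodic with zero average, and by Koebe's theorem it is bounded by $4$ for $2\pi|y|\le X-2\pi$. Its Fourier series then gives $|F''/F'|\le Ce^{2\pi|y|-X}$ in the smaller strip. We integrate twice, using that $F'-1$ and $F-\id-\beta$ both have real zeros.

\begin{lemma}\label{lem:step}
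There are absolute constants $C_0,X_0\ge1$ with the following property. Let $\omega\in(0,1)$, $X\ge X_0$, $Y=r_\omega(X+C_0)$ and $F\in\mathcal S(1/\omega,Y)$. Then $K$ can be chosen so that $F_-\in\mathcal S(\omega,X)$ and
\begin{equation}\label{eq:step}
\frac{\min_{[0,1]}K'}{\max_{[0,1]}K'}\ge\frac{\omega^2}{C_0},\qquad\Lambda(F_-,1/\omega)\ge\frac1{C_0(\omega Y)^2}.
\end{equation}
\end{lemma}

\begin{proof}
All the constants in this proof are absolute and independent of $C_0$. Put $p=1/\omega$ and $u=F-\id-p$. Let $\varepsilon_0$ be a small constant, to be fixed in Step 3. By \eqref{eq:koebe}, there is $C_1$ such that, with $2\pi H=Y-C_1$,
\[
|u|+|u'|\le\varepsilon_0e^{2\pi(|y|-H)}\quad\text{for }|y|\le H+1 .
\]
Since $Y\ge X_0$, we may assume that $H$ is large and that $2\pi H\ge Y/2$.

\smallskip
\emph{Step 1: gluing.} Let $\chi$ be an even smooth cutoff with $|\chi'|\le2$, equal to $1$ for $|y|\le H$ and to $0$ for $|y|\ge H+1$. Then
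\[
\tilde F(z)=z+p+\chi(y)u(z)
\]
is a diffeomorphism of $\C$ that commutes with $z\mapsto z+1$ and with conjugation. It is conformal outside the bands $H\le|y|\le H+1$.

Fix a smooth function $\chi_1$, equal to $0$ on $(-\infty,-\frac12]$ and to $1$ on $[-\frac14,\infty)$. Define
\[
\psi(z)=z+\chi_1(x-p)\,\chi(y)\,u(z-p),\qquad-\tfrac14\le x\le p+\tfrac14 .
\]
The relation $\psi(z+p)=\tilde F(\psi(z))$ holds for $|x|\le\frac14$, and we use it to extend $\psi$ to $\C$. The map $\psi$ sends $\Pi=\{0\le x\le p\}$ diffeomorphically onto the region between $i\R$ and $\tilde F(i\R)$. This region is a fundamental domain of $\tilde F$, so $\psi$ is a diffeomorphism of $\C$.

Let $\mu$ be the $p$-periodic Beltrami coefficient that agrees with that of $\psi$ on $\Pi$. On $\Pi$ it is supported in $\{x\ge p-\frac12,\ |y|\le H+1\}$, where $|\mu|\le C\varepsilon_0e^{2\pi(|y|-H)}$. For small $\varepsilon_0$ we thus have $|\mu|\le\frac12$, and the $L^1$ and $L^2$ norms of $\mu$ on $\Pi$ are at most $1$. Let $\xi$ be the quasiconformal map with coefficient $\mu$ that fixes $0$ and commutes with $z\mapsto z+p$. It commutes with conjugation.

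\smallskip
\emph{Step 2: the function $e=\xi-\id$ is bounded.} This function is $p$-periodic, and it extends holomorphically to both ends of the cylinder $\C/p\Z$. By Stokes' theorem, $\|\partial e\|_{L^2(\Pi)}=\|\db e\|_{L^2(\Pi)}$. From $\db e=\mu(1+\partial e)$ we get $\|\partial e\|_{L^2(\Pi)}\le2$, and then $\|\db e\|_{L^1(\Pi)}\le3$. By Liouville's theorem, for some constant $e_0$,
\[
e(z)=e_0+\frac1p\int_\Pi\cot\frac{\pi(z-\zeta)}p\;\db e(\zeta)\,dA(\zeta).
\]
Since $p\ge1$, the kernel has uniformly bounded $L^1$ norm on unit disks. So the average of $|e-e_0|$ on any unit disk $\Delta$ is at most $C$. Moreover, $\xi$ is a $3$-quasiconformal map of the plane, so
\[
(\operatorname{diam}\xi(\Delta))^2\le C\operatorname{area}\xi(\Delta)\le C\int_\Delta|1+\partial e|^2\le C .
\]
Thus $|e-e_0|\le C$. Since $e(0)=0$, we get $|e|\le C_2$, where $C_2$ does not depend on $\varepsilon_0$.

\smallskip
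\emph{Step 3: the map on the quotient.} Put $K_1=\omega\,\xi\circ\psi^{-1}$, so that $K_1\circ\tilde F=K_1+1$ and $K_1(0)=0$. Let $R=2C_2+2$ and $Q=\{-R\le x\le p+R\}$. Each point of $Q$ is brought into $\psi(\Pi)$ by at most $2R+2$ iterates of $\tilde F^{\pm1}$. We can therefore fix $\varepsilon_0$ so that $|\psi^{-1}-\id|\le1$ on $Q$. Then
\begin{equation}\label{eq:K1}
|K_1(z)-\omega z|\le(C_2+1)\,\omega\quad\text{on }Q .
\end{equation}
The map $K_1$ is conformal inside $\psi(\Pi)$. By its functional equation, it is conformal in $Q$ outside disks of radius $C$ around the four points $\pm iH$ and $p\pm iH$. Since $H$ is large, \eqref{eq:K1} and Cauchy's estimate give
\begin{equation}\label{eq:K1der}
\omega/2\le K_1'\le3\omega/2\quad\text{on }[0,p].
\end{equation}

Define $F_1$ by $F_1(K_1(z))=K_1(z+1)$. It induces a homeomorphism of $\C/\Z$ that commutes with conjugation. Taking $z$ in the fundamental domain $\psi(\Pi)$, we see that $|F_1-\id|\le C\omega$, and that $F_1$ is conformal except within distance $C\omega$ of $\pm i\omega H$.

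\smallskip
\emph{Step 4: a M\"obius change of variables.} In the variable $w=e^{2\pi iz}$, the map $F_1$ is a homeomorphism of the sphere that preserves the unit disk. The singularities at $0$ and $\infty$ are removable. Put $\rho=e^{-2\pi\omega H}$. The hyperbolic metric of the disk is $2\pi|dz|/\sinh(2\pi y)$. Hence the point $F_1^{-1}(\rho)$, and all points of the disk where $F_1$ is not conformal, lie within hyperbolic distance
\[
\varrho=\frac{C\omega}{\sinh(2\pi\omega H)}
\]
of $\rho$. Let $\mathcal M(w)=(w-\rho)/(1-\rho w)$. By symmetry, $\mathcal M\circ F_1\circ\mathcal M^{-1}$ is univalent and omits $0$ and $\infty$ on the annulus $\varrho<|w|<1/\varrho$.

If $\omega Y\le1$, then $\omega^{-1}\sinh(2\pi\omega H)\ge Y/2$. If $\omega Y\ge1$, then $\sinh(2\pi\omega H)\ge\frac14e^{\omega Y-C_1}$. In both cases, provided that $C_0$ is large,
\[
\log(1/\varrho)\ge r_\omega^{-1}(Y)-C\ge X .
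\]
Let $K_2:\R\to\R$ be the lift of $\mathcal M$ on the unit circle that fixes $0$, and put $K=K_2\circ K_1|_\R$. Then $F_-=K_2\circ F_1\circ K_2^{-1}$ belongs to $\mathcal S(\omega,X)$.

\smallskip
\emph{Step 5: the derivatives.} Put $\tau=\frac{1-\rho}{1+\rho}=\tanh(\pi\omega H)$, so that $\omega/2\le\tau\le\omega Y$. The Poisson kernel $K_2'$ satisfies
\[
\tau\le K_2'\le K_2'(0)=1/\tau,\qquad K_2'\le2\tau\ \text{ on }[\tfrac14,\tfrac34].
\]
Together with \eqref{eq:K1der}, this gives the first inequality in \eqref{eq:step}.

Let $k=\lfloor p/2\rfloor$. If $\omega$ is less than a suitable constant $\omega_0$, then $K_1(k)\in[\frac14,\frac34]$ by \eqref{eq:K1}. In that case,
\[
DF_-^{-k}(K(k))=\frac{K'(0)}{K'(k)}\ge\frac1{6\tau^2},
\]
which gives the second inequality. If $\omega\ge\omega_0$, the second inequality follows from $\Lambda\ge1$ when $C_0$ is large.
\end{proof}

\subsection{An Arithmetic Lemma}

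We use the notation of Section~\ref{sec:classes} and write $r_n=r_{\alpha_n}$.

\begin{lemma}\label{lem:arith}
Let $\alpha\notin\HH$ be irrational. There is $n_0$ such that the sequence defined by $X_{n_0}=X_0$ and $X_{n+1}=r_n(X_n+C_0)$ satisfies
\[
\liminf_{n\to\infty}\frac{V_n+\log X_{n+1}}{\ell_n}=0 .
\]
\end{lemma}

\begin{proof}
Each $r_n$ is convex, with $r_n(0)=1$ and $r_n'(t)=\min(e^t,1/\alpha_n)\ge1$. If $\alpha$ is a Brjuno number, Theorem~\ref{thm:yoccoz} gives $j$ such that the sequence $R_j=0$, $R_{n+1}=r_n(R_n)$ satisfies $R_n<B(\alpha_n)$ for all $n\ge j$. Otherwise we take $j=0$. Define $Y_{j+1}=0$ and $Y_{n+1}=r_n(Y_n)$.

We have $Y_{n+1}\ge Y_n+1$. Of any two consecutive indices, one has $1/\alpha_n>\sqrt2$. For such an index, $Y_{n+1}\ge\frac43Y_n$ when $n$ is large. In particular, $\sum_{n>j+1}1/Y_n<\infty$.

Call $n$ \emph{exponential} if $Y_n<\ell_n$, so that $Y_{n+1}=e^{Y_n}$. We claim that there are infinitely many such indices. If not, then for all large $n$,
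\[
e^{-V_{n+1}}Y_{n+1}=e^{-V_n}Y_n-e^{-V_n}(\ell_n-1).
\]
If $\alpha$ is not a Brjuno number, this forces $Y_n$ to become negative. If $\alpha$ is a Brjuno number, then $R_n>Y_n$ satisfies the same recursion. So $e^{-V_n}(R_n-Y_n)$ is eventually a positive constant. This is impossible, because $e^{-V_n}B(\alpha_n)=\sum_{k\ge n}e^{-V_k}\ell_k\to0$. The claim follows.

Put $t_n=(X_n+C_0)/Y_n$. If $t_n\le1$, convexity gives $X_{n+1}\le t_nY_{n+1}+1$, and hence
\begin{equation}\label{eq:tn}
t_{n+1}\le t_n+(1+C_0)/Y_{n+1}.
\end{equation}
We choose $n_0$ so large that $t_n\le\frac12$ for all $n\ge n_0$. At an exponential index, $X_{n+1}=e^{t_nY_n}\le Y_{n+1}^{1/2}$. So $t_{n+1}\to0$ along these indices, and then $t_n\to0$ by \eqref{eq:tn}. Thus $\log X_{n+1}=t_nY_n=o(\ell_n)$ along the exponential indices.

It remains to show that $\ell_n/V_n$ is unbounded along them. Suppose that $\ell_n\le CV_n$ at every exponential index, and put $\kappa_n=V_n/Y_n$. At a large exponential index,
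\[
\kappa_{n+1}\le(1+C)V_ne^{-Y_n}\le\kappa_n/2 .
\]
At any other index we have $Y_{n+1}\ge e^{\ell_n}$, so
\[
\kappa_{n+1}\le\frac{Y_n}{Y_{n+1}}\kappa_n+\frac{\log Y_{n+1}}{Y_{n+1}} .
\]
Therefore $\kappa_{n+2}\le\frac34\kappa_n+o(1)$, and $\kappa_n\to0$. But $\kappa_n>V_n/\ell_n\ge1/C$ at every exponential index. This contradiction finishes the proof.
\end{proof}

\subsection{Proof of the Lower Bound}

We may assume that $\alpha\in(0,1)$. Let $n_0$ and $X_n\ge X_0$ be as in Lemma~\ref{lem:arith}. For $N>n_0$ we define maps $F_{n,N}\in\mathcal S(\alpha_n,X_n)$ by descending induction on $n$. We start from $F_{N,N}(x)=x+\alpha_N$. To obtain $F_{n,N}$, we apply Lemma~\ref{lem:step} to
\[
F_{n+1,N}+\lfloor1/\alpha_n\rfloor\in\mathcal S(1/\alpha_n,X_{n+1}).
\]
For $n_0\le n<N$, the inequalities \eqref{eq:step} and \eqref{eq:transfer} give
\begin{equation}\label{eq:final}
\Lambda\big(F_{n_0,N},\,3^ne^{V_n+\ell_n}\big)\ge C_0^{-n-1}\,e^{2\ell_n-2V_n}\,X_{n+1}^{-2}.
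\end{equation}

We may assume that $X_0$ is large. By \eqref{eq:koebe}, a subsequence of the maps $F_{n_0,N}$ converges near $\R$ to an analytic diffeomorphism $F$ with rotation number $\alpha_{n_0}$. The limit satisfies \eqref{eq:final} for every $n\ge n_0$. Since $n=O(V_n)$, Lemma~\ref{lem:arith} gives
\begin{equation}\label{eq:limsup}
\limsup_{N\to\infty}\frac{\log\Lambda(F,N)}{\log N}\ge2 .
\end{equation}

We now carry out the remaining $n_0$ steps by \eqref{eq:unrenorm}, with arbitrary analytic choices of $K$. This gives an analytic diffeomorphism $g$ with rotation number $\alpha$. By \eqref{eq:transfer}, it still satisfies \eqref{eq:limsup}. The map $x\mapsto-g^{-1}(-x)$ has the same rotation number as $g$. Replacing $g$ by this map if necessary, we may assume that the growth occurs for negative iterates. The upper limit is at most $2$ by part (i). This proves Theorem~\ref{thm:growth}(ii). \qed

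\end{document}
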